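# CORRELATION TIME OF THE SINGLE-CLUSTER MONTE CARLO ALGORITHM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give rigorous bounds on the relaxation time of Wolff's single-cluster algorithm for the Ising ferromagnet. On every graph with $n$ sites and at every temperature, the algorithm relaxes in $O(n\ln^4 n)$ cluster flips. This is optimal up to the logarithms, and it implies that the algorithm never flips more than $O(\ln^4 n)$ times as many spins as a single-spin algorithm needs attempts. We also show that the relaxation time in sweeps is at least proportional to the specific heat, which extends the Li–Sokal bound to single clusters. At the mean-field critical point this lower bound is attained: the dynamic exponent is $0$, against $1$ for the Swendsen–Wang algorithm. The main tool is a variance inequality for the cluster of one site in independent percolation.

## I. Monte Carlo Averages

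A Monte Carlo calculation replaces an equilibrium average by a time average along a Markov chain. Suppose the chain is ergodic and satisfies detailed balance. If $\sigma,\sigma'$ are successive states in equilibrium, put

$$\mathcal E(f)=\tfrac12E\big(f(\sigma)-f(\sigma')\big)^2,\qquad \tau=\max_f\frac{\operatorname{Var}f}{\mathcal E(f)}. \tag{1}$$

The *relaxation time* $\tau$ is the inverse of the spectral gap.

The statistical error of an observable $f$ depends on its correlation time $\tau_f$, the sum of its normalized autocorrelations over all lags $t\ge1$. This sum is a weighted average of $\lambda/(1-\lambda)$ over the eigenvalues $\lambda\neq1$. That function is increasing and convex, so

$$\frac{\operatorname{Var}f}{\mathcal E(f)}-1\le\tau_f\le\tau-1. \tag{2}$$

Wang's review [1] reports how much the cluster algorithms of Swendsen and Wang [2] and of Wolff [3] reduce these times, and notes that the single-cluster version seems to be the more efficient. Our purpose is to put bounds on that version which are proved rather than measured.

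## II. Ising Model and Its Clusters

Take any simple graph with $n$ sites and $m\ge1$ edges, with couplings $K_e=J_e/k_BT\in(0,\infty)$. A configuration $\sigma\in\{\pm1\}^n$ has probability proportional to $e^{-H}$, where

$$H=-\sum_{e=uv}K_e\sigma_u\sigma_v .$$

With $M=\sum_x\sigma_x$, we write

$$\chi=\frac{\langle M^2\rangle}{n},\qquad C_H=\frac{\operatorname{Var}H}{n},\qquad D=\max_x\sum_{e\ni x}K_e,\qquad \Lambda=1+\ln m .$$

### A. Wolff algorithm

One step of the algorithm is equivalent to the following.

1. Open each edge whose two spins agree, independently with probability $1-e^{-2K_e}$. Call the set of open edges $\omega$.
2. Choose a site $x$ uniformly at random.
3. Flip the cluster $C_x$ of $x$ in $\omega$.

In practice only $C_x$ is grown. The chain is irreducible, since any single spin can be flipped. It is aperiodic, since two parallel neighbors can be flipped one at a time and flipped back together.

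In equilibrium, $\omega$ has the Fortuin–Kasteleyn distribution. Given $\omega$, the clusters carry independent uniform signs [4]. The mean size of the flipped cluster is therefore $\chi$, and the relaxation time measured in sweeps of $n$ flipped spins is

$$\bar\tau=\chi\tau/n .$$

### B. Even subgraphs

Let $t_e=\tanh K_e$. For an edge set $\alpha$, let $w(\alpha)=\prod_{e\in\alpha}t_e$, and let $\partial\alpha$ be its set of sites of odd degree. With $Z=\sum_{\partial\eta=\emptyset}w(\eta)$, the high-temperature expansion gives

$$Z^{-1}\sum_{\partial\alpha=\{x\}\triangle\{z\}}w(\alpha)=\langle\sigma_x\sigma_z\rangle\le1. \tag{3}$$

Draw an even subgraph $\eta$ with probability $w(\eta)/Z$. Draw independently an edge set $\xi$ that contains each $e$ with probability $t_e$, and call its law $P_t$. Then $\omega=\eta\cup\xi$ has the Fortuin–Kasteleyn distribution [5], and

$$P(\eta,\omega)=Z^{-1}P_t(\omega)\,\mathbf 1[\eta\subset\omega,\ \partial\eta=\emptyset]. \tag{4}$$

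In particular, given $\eta$, the set $\omega$ is an independent percolation in which the edges of $\eta$ are surely open.

## III. Critical Slowing Down

**Theorem 1.** *For every graph and all ferromagnetic couplings, the Wolff algorithm satisfies*

$$\tau\le65\,n\,(1+\ln m)^4 .$$

The order $n$ cannot be lowered. Indeed $\sum_x\mathcal E(\sigma_x)=2\chi$, so $\tau\ge n/(2\chi)$. This is of order $n$ whenever the susceptibility is bounded.

Theorem 1 also compares cluster and local algorithms. Any reversible algorithm that changes at most one spin per attempt has $\mathcal E(M)\le2$. Its relaxation time $\tau_{\rm loc}$ is thus at least $n\chi/2$ attempts, a bound that goes back to [6]. Hence

$$\chi\tau\le130\,\Lambda^4\,\tau_{\rm loc}. \tag{5}$$

The left side is the mean number of spins that the Wolff algorithm flips in one relaxation time. Up to logarithms, it cannot lose to the Metropolis algorithm on any ferromagnet.

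**Theorem 2.** *For every graph and all ferromagnetic couplings, the Wolff algorithm satisfies $\mathcal E(H)\le4D\chi$. Consequently*

$$\bar\tau\ge\frac{C_H}{4D},\qquad \tau_H\ge\frac{nC_H}{4D\chi}-1 .$$

On a critical lattice of side $L$, write $\bar\tau\sim L^z$, $C_H\sim L^{\alpha/\nu}$ and $\chi\sim L^{\gamma/\nu}$. Whenever these exponents exist, the two theorems give

$$\alpha/\nu\le z\le\gamma/\nu. \tag{6}$$

On the critical square torus, $C_H$ grows like $\ln L$ [7]. So $\bar\tau\ge c\ln L$, and the algorithm does not remove critical slowing down completely there. In the mean-field model it does.

**Theorem 3.** *On the complete graph at the critical coupling $K_e=1/n$, the time $\tau$ is of order $\sqrt n$. Thus $\bar\tau$ stays between two positive constants.*

For the same model, the Swendsen–Wang algorithm needs order $n^{1/4}$ sweeps to mix [8]. With the usual identification $n=L^4$, this is the exponent $z=1$ quoted in [1]. Theorem 3 gives $z=0$.

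## IV. A Variance Inequality for Percolation

In this section the edges are open independently with arbitrary probabilities $p_e$, on a multigraph with at most $m$ edges. Conditioning on the states of some edges leaves a model of the same kind.

Fix a root $x$ and call its cluster $S$. Let $g$ be a function of the partition of the sites into clusters. For a cluster $C\ne S$, let $h(C)$ be the change in $g$ when $S$ and $C$ are merged, and put $h(S)=0$.

**Proposition.** *With $\kappa=85\Lambda^4$,*

$$\operatorname{Var}\big(E[g\mid S]\big)\le\kappa\,E\sum_{C\ne S}h(C)^2. \tag{7}$$

The usual Efron–Stein inequality would count $C$ once for every edge between $S$ and $C$. In (7) each cluster is counted once. This is what allows a comparison with cluster flips.

By deleting and contracting edges, we may assume $0<p_e<1$. Put

$$\varepsilon_e=\frac{\omega_e-p_e}{\sqrt{p_e(1-p_e)}},\qquad y_e=\sqrt{\frac{p_e}{1-p_e}} .$$

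A closed edge has $\varepsilon_e=-y_e$. For any function $\Phi$,

$$E[\Phi\,\varepsilon_e]=y_e\,E\big[\Phi(\omega\cup e)-\Phi(\omega)\big]. \tag{8}$$

An edge *touches* a cluster if at least one of its ends lies in it.

### A. Fluctuations carried by clusters

**Lemma 1.** *For fixed real numbers $a_e$, let $X(C)=\sum_{e\text{ touching }C}a_e\varepsilon_e$. Then*

$$E\sum_CX(C)^2\le2\Lambda\sum_ea_e^2 .$$

*Proof.* Normalize so that $\sum a_e^2=1$, and let $V(C)=\sum_{e\text{ touching }C}a_e^2$. Then

$$\sum_CX(C)^2\le\sum_{e:\,a_e\ne0}a_e^2\sum_{z\in e}\frac{X(C_z)^2}{V(C_z)} .$$

Fix $e$ and $z\in e$. Reveal $e$ first. Then reveal, one at a time, the edges touching the part of $C_z$ found so far. Let $X_i,V_i$ be the partial sums after $i$ edges.

The number $V_i$ is known before the $i$th edge is revealed, and $V_i\ge V_{i-1}$. For $i\ge2$ it follows that

$$E\Big[\frac{X_i^2}{V_i}\,\Big|\,\text{past}\Big]=\frac{X_{i-1}^2+V_i-V_{i-1}}{V_i}\le\frac{X_{i-1}^2}{V_{i-1}}+\ln\frac{V_i}{V_{i-1}} .$$

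Since $V_1=a_e^2$ and $E[X_1^2/V_1]=1$, we get $E[X(C_z)^2/V(C_z)]\le1+\ln(1/a_e^2)$. Finally, $\sum_ea_e^2\ln(1/a_e^2)\le\ln m$. ∎

### B. Weight of the root cluster

**Lemma 2.** *For fixed site weights $c(v)$, write $c(C)=\sum_{v\in C}c(v)$. Then*

$$\operatorname{Var}c(S)\le8\Lambda^2\,E\sum_{C\ne S}c(C)^2 .$$

*Proof.* Let $\Phi=c(S)$. Take real numbers $a_e$, and let $A(C)$ be the sum of $a_ey_e$ over the edges between $S$ and $C$. By (8),

$$\sum_ea_eE[\Phi\varepsilon_e]=E\sum_{C\ne S}c(C)A(C).$$

The edges between $S$ and $C$ are closed. Hence $A(C)=X'(C)-X(C)$, where $X'(C)$ is $X(C)$ with the edges touching $S$ left out.

Given $S$, the edges not touching $S$ form an independent percolation, so Lemma 1 applies to $X'$ as well as to $X$. Therefore $E\sum_{C\ne S}A(C)^2\le8\Lambda\sum a_e^2$. Take $a_e=E[\Phi\varepsilon_e]$ and use Cauchy–Schwarz to obtain

$$\sum_e\big(E[\Phi\varepsilon_e]\big)^2\le8\Lambda\,E\sum_{C\ne S}c(C)^2. \tag{9}$$

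Now reveal all the edges in a uniformly random order. When $j$ edges remain, the next increment of the martingale $E[\Phi\mid\text{past}]$ has conditional variance

$$\frac1j\sum_{e\text{ unrevealed}}\big(E[\Phi\varepsilon_e\mid\text{past}]\big)^2 .$$

Apply (9) to the conditioned model, take expectations, and use $\sum_{j\le m}1/j\le\Lambda$. ∎

### C. Proof of the Proposition

Grow $S$ from the root by a fixed rule. At step $i$, test an untested edge $e_i$ leading from the current cluster to a site $v_i$ outside it. Add $v_i$ if the edge is open. Stop when no such edge remains, and set all later terms to zero. There are at most $m$ steps.

Let $\mathcal F_i$ be the history after $i$ steps, and write $y_i=y_{e_i}$. The edges not touching $S$ are never tested, so $E[g\mid\mathcal F_m]=E[g\mid S]$. By (8), the increments of $E[g\mid\mathcal F_i]$ are $a_i\varepsilon_{e_i}$, where

$$a_i=y_i\,E[h(C_{v_i})\mid\mathcal F_{i-1}]. \tag{10}$$

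The left side of (7) is thus $a^2:=E\sum_ia_i^2$.

For an interval $I$ of steps, define random nonnegative site weights and their norm by

$$c_I(v)=\sum_{i\in I:\,v_i=v}|a_i|y_i,\qquad U_I^2=E\sum_{C\ne S}c_I(C)^2 .$$

Write $U$ for $U_I$ when $I$ contains all the steps. By (10) and Cauchy–Schwarz,

$$a^2=E\sum_ia_iy_ih(C_{v_i})\le U\Big(E\sum_{C\ne S}h(C)^2\Big)^{1/2}. \tag{11}$$

It remains to prove $U^2\le\kappa a^2$. Expand $U^2$ as a sum over pairs of steps $(i,j)$.

For the diagonal terms, note that $v_i\notin S$ requires $e_i$ to be closed. They contribute at most $E\sum_ia_i^2y_i^2(1-p_{e_i})\le a^2$.

For the other terms, split the steps dyadically into $\lceil\log_2m\rceil\le1.45\Lambda$ levels. Each pair $i<j$ lies in $I\times I'$ for exactly one pair of sibling intervals, with $I$ before $I'$. The pairs in $I\times I'$ contribute

$$E\sum_{j\in I'}|a_j|\,b_j,\qquad b_j=y_j\,E\big[c_I(C_{v_j})\mathbf 1[v_j\notin S]\,\big|\,\mathcal F_{j-1}\big].$$

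The weights $c_I$ are known at the end of $I$. By (8), the $b_j$ are therefore the martingale coefficients of $c_I(S)$. Lemma 2, applied conditionally on the history at the end of $I$, gives

$$E\sum_{j\in I'}b_j^2\le8\Lambda^2U_I^2 .$$

The intervals of one level are disjoint and the weights are nonnegative, so $\sum_IU_I^2\le U^2$ on each level. By Cauchy–Schwarz, one level contributes at most $\sqrt8\,\Lambda\,aU$. Hence

$$U^2\le a^2+2(1.45\Lambda)\sqrt8\,\Lambda\,aU .$$

This gives $U\le9.21\Lambda^2a$, and so $U^2\le\kappa a^2$. ∎

## V. Relaxation on an Arbitrary Graph

We now prove Theorem 1. Fix a function $f$ of the spins. Given $\omega$, expand it in the cluster signs $s_C$:

$$f=\sum_{\mathcal A}\hat f(\mathcal A)\prod_{C\in\mathcal A}s_C ,$$

where $\mathcal A$ runs over sets of clusters. Then

$$\mathcal E(f)=\frac2n\sum_x\mathcal E_x,\qquad \mathcal E_x=E\sum_{\mathcal A\ni C_x}\hat f(\mathcal A)^2. \tag{12}$$

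For any partition of the sites, let $g$ be the uniform average of $f$ over the configurations that are constant on its blocks. Thus $g(\omega)=E[f\mid\omega]=\hat f(\emptyset)$. Merging $C_x$ with $C$ changes $g$ by $h_x(C)=\hat f(\{C_x,C\})$, so

$$E\sum_{C\ne C_x}h_x(C)^2\le\mathcal E_x. \tag{13}$$

For any edge set $\alpha$, put $F(\alpha)=E\,g(\alpha\cup\xi)$. Then

$$\operatorname{Var}f=E\operatorname{Var}(f\mid\omega)+E\operatorname{Var}(g\mid\eta)+\operatorname{Var}F(\eta). \tag{14}$$

We bound the three terms in turn.

### A. Cluster signs and added edges

Every nonempty $\mathcal A$ contains some $C_x$. The first term of (14) is therefore at most $\sum_x\mathcal E_x$.

For the second term, condition on $\eta$ and reveal the clusters of the sites $1,\dots,n$ in order. If $x$ lies in an earlier cluster, nothing is revealed at stage $x$. Otherwise the remaining sites carry an independent percolation, and the Proposition bounds the variance of the increment of the conditional expectation of $g$. Summing over $x$ and using (13),

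$$E\operatorname{Var}(g\mid\eta)\le\kappa\sum_x\mathcal E_x. \tag{15}$$

### B. Switching cycles

For each even subgraph $\zeta$, fix a decomposition into edge-disjoint oriented simple cycles. Let $\eta,\eta'$ be independent copies, and let $\zeta=\eta\triangle\eta'$.

Switching a cycle $\gamma$ of $\zeta$ means replacing $(\eta,\eta')$ by $(\eta\triangle\gamma,\eta'\triangle\gamma)$. This preserves $\zeta$ and the weight $w(\eta)w(\eta')$. Switching all the cycles exchanges $\eta$ and $\eta'$. Each orbit of the switchings is thus a hypercube with uniform measure, on which the two copies are antipodal.

For a function $\Phi$ on a hypercube, Enflo's inequality [9] states that

$$E\big(\Phi(u)-\Phi(-u)\big)^2\le\sum_iE\big(\Phi(u)-\Phi(u^{(i)})\big)^2,$$

where $u^{(i)}$ has its $i$th coordinate reversed. It is immediate from the Fourier expansion. Applied on each orbit, it gives

$$2\operatorname{Var}F\le E\sum_\gamma\big(F(\eta)-F(\eta\triangle\gamma)\big)^2 .$$

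Let $\gamma$ have length $\ell$. Start at a site $x\in\gamma$, and let $\eta_i^x$ be $\eta$ with the first $i$ edges of $\gamma$ switched. Cauchy–Schwarz costs a factor $\ell$, and averaging over the $\ell$ starting sites removes it:

$$\big(F(\eta)-F(\eta\triangle\gamma)\big)^2\le\sum_{x\in\gamma}\sum_{i=1}^{\ell}\big(F(\eta_i^x)-F(\eta_{i-1}^x)\big)^2 .$$

Consider one term, and let $e$ be the edge switched at step $i$. Let $\alpha$ be whichever of $\eta_{i-1}^x,\eta_i^x$ does not contain $e$. Then $\partial\alpha=\{x\}\triangle\{z\}$ for one end $z$ of $e$. Call the other end $z'$, and put $\alpha'=\alpha\triangle\zeta\triangle e$. We have

$$\partial\alpha'=\{x\}\triangle\{z'\},\qquad w(\eta)w(\eta')=t_e\,w(\alpha)w(\alpha').$$

The data $(x,z,z',\alpha,\alpha')$ determine $\zeta$, then $\gamma$ and $i$, and then $\eta$ and $\eta'$. So no such set of data occurs twice. Summing over $\alpha'$ by (3),

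$$2\operatorname{Var}F\le\sum_xW_x,\qquad W_x=\sum_{e=(z,z')}t_e\sum_{\partial\alpha=\{x\}\triangle\{z\}}\frac{w(\alpha)}Z\big(F(\alpha\cup e)-F(\alpha)\big)^2. \tag{16}$$

Here each edge is taken with both orientations.

### C. From switched paths to cluster growth

We claim that

$$W_x\le E\operatorname{Var}\big(E[g\mid\eta,C_x]\,\big|\,\eta\big). \tag{17}$$

Fix $x$ and $e=(z,z')$, and write $\nabla_eg=g(\omega\cup e)-g(\omega)$. Consider the finite measure

$$\nu(\alpha,\omega)=Z^{-1}P_t(\omega)\,\mathbf 1[\alpha\subset\omega,\ \partial\alpha=\{x\}\triangle\{z\}].$$

Its first marginal is $w(\alpha)/Z$, and $F(\alpha\cup e)-F(\alpha)=\nu[\nabla_eg\mid\alpha]$.

Grow $C_x$ as in Section IV C, on the original graph and by a rule that looks only at $\omega$. The tested open edges form a spanning tree of $C_x$. For $z\in C_x$, let $\Gamma$ be the path from $x$ to $z$ in this tree. By (4), the map

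$$(\eta,\omega)\mapsto(\eta\triangle\Gamma,\omega)$$

is a measure-preserving bijection from $P$ restricted to $\{z\in C_x\}$ onto $\nu$.

Let $\Theta$ be the history just before $e$ is tested from $z$ towards $z'$, or a null symbol if this never happens. By Jensen's inequality, the inner sum in (16) is at most $\int\nu[\nabla_eg\mid\alpha,\Theta]^2\,d\nu$.

If $\Theta$ is null, then $z'\in C_x$ and $\nabla_eg=0$. Otherwise $\Theta$ determines $\Gamma$. Conditioning on $(\alpha,\Theta)$ under $\nu$ is then the same as conditioning on $(\eta,\Theta)$ under $P$. Summing over the oriented edges gives

$$W_x\le E\sum_it_{e_i}\big(E[\nabla_{e_i}g\mid\eta,\mathcal F_{i-1}]\big)^2 .$$

The terms with $e_i\in\eta$ vanish. For the others, (8) shows that the $i$th increment of $E[g\mid\eta,\mathcal F_i]$ has conditional variance

$$\frac{t_{e_i}}{1-t_{e_i}}\big(E[\nabla_{e_i}g\mid\eta,\mathcal F_{i-1}]\big)^2 .$$

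The expectations of these variances add up to the right side of (17). This proves the claim.

The Proposition and (13) now give $W_x\le\kappa\mathcal E_x$. Collecting the three terms of (14) and using (12),

$$\operatorname{Var}f\le\Big(1+\frac32\kappa\Big)\frac n2\,\mathcal E(f)\le65\,n\Lambda^4\,\mathcal E(f).$$

Theorem 1 is proved. ∎

## VI. The Specific-Heat Bound

We prove Theorem 2. Let $p_e=1-e^{-2K_e}$, and define

$$X=\sum_e2K_e\Big(1-\frac{\omega_e}{p_e}\Big),$$

where the sum is over the edges that touch $C_x$ and whose spins agree in $\sigma$.

Given $\sigma$ and $x$, reveal these edges one at a time as the cluster grows. Then $X$ is the final value of a martingale. The increment at $e$ has variance $(2K_e)^2/(e^{2K_e}-1)\le2K_e$. Therefore

$$EX^2\le2D\,E|C_x|=2D\chi .$$

Define $X'$ in the same way from the flipped configuration $\sigma'$, with the same $\omega$ and $x$. The triples $(\sigma,\omega,x)$ and $(\sigma',\omega,x)$ have the same law, so $EX'^2=EX^2$.

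An edge inside $C_x$ contributes equally to $X$ and $X'$. A boundary edge is closed. It contributes $2K_e$ to $X$ if its spins agree before the flip, and $2K_e$ to $X'$ otherwise. Hence

$$H(\sigma')-H(\sigma)=X-X' .$$

It follows that $\mathcal E(H)\le2EX^2\le4D\chi$. The other two statements follow from (1) and (2). ∎

## VII. The Mean-Field Model

We prove Theorem 3. Throughout, $n$ is large, and $\lesssim$ and $\asymp$ hide constants that do not depend on $n$. By symmetry the magnetization is itself a reversible chain. Call its equilibrium law $\pi$ and its transition matrix $P$.

With $u=(M+1)/(n+1)$, direct computation gives

$$\ln\frac{\pi(M+2)}{\pi(M)}=-2(\operatorname{artanh}u-u)+\frac{2u}n .$$

Summing, we find constants $c,c'>0$ such that for $0\le N\le M$,

$$-c'\,\frac{M^4-N^4}{n^3}\le\ln\frac{\pi(M)}{\pi(N)}\le1-c\,\frac{M^4-N^4}{n^3}, \tag{18}$$

where the left inequality requires $M\le n/2$.

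Thus $M$ is spread over the scale $n^{3/4}$. In particular $\chi\asymp\sqrt n$, and $C_H\asymp1$ because $H=(n-M^2)/2n$. Theorem 2 gives $\tau\gtrsim\sqrt n$. It remains to prove the matching upper bound.

### A. Size of the flipped cluster

Let $d(s)=s\coth(s/n)-n$. For $0<s\le n$,

$$\frac{s^2}{4n}\le d(s)\le\frac{s^2}{3n},\qquad 0\le d'(s)\le\frac23 .$$

**Lemma 3.** *Fix $A>0$. If $M\ge0$, $1\le s\le n$ and $|M-s-d(s)|\le An/\sqrt s$, then*

$$P(M,M-2s)\gtrsim s^{-3/2}+s^{3/2}n^{-2},$$

*with a constant depending only on $A$.*

*Proof.* Put $q=e^{-2/n}$. There are $k=(n+M)/2$ plus spins, and the seed is one of them with probability at least $\frac12$.

Process the sites of a growing cluster one per round. Each other plus site attaches at an independent geometric round, which is at most $j$ with probability $1-q^j$. The cluster has size $s$ if and only if exactly $s-1$ sites attach by round $s$, and at least $j$ of them attach by round $j$ for every $j<s$. This is the classical representation used in [10]. The probability of size $s$ is therefore

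$$\rho_s\;P\big(\mathrm{Bin}(k-1,1-q^s)=s-1\big),\qquad \rho_s=P\Big(U_{(j)}\le\frac{1-q^j}{1-q^s}\ \text{ for all }j<s\Big),$$

where the $U_{(j)}$ are the order statistics of $s-1$ independent uniform variables on $[0,1]$.

We first treat the binomial factor. The identity

$$k(1-q^s)-s=\tfrac12(1-q^s)\big(M-s-d(s)\big)$$

shows that its mean is within $A\sqrt s+1$ of $s-1$. Its variance is of order $s$, and $s\le k$ for large $n$. By Stirling's formula, the factor is $\gtrsim s^{-1/2}$.

It remains to show that $\rho_s\gtrsim1/s+s^2/n^2$. Put $\delta=\tanh(s/2n)$. The function $(1-q^j)/(1-q^s)$ is concave in $j$ and equals $(1+\delta)/2$ at $j=s/2$. So it is at least the smaller of

$$(1+\delta)\frac js\qquad\text{and}\qquad\delta+(1-\delta)\frac js .$$

Let $A_1$ and $A_2$ be the events that all $U_{(j)}$ lie below the first and the second line, respectively. Both events are decreasing, so $\rho_s\ge P(A_1)P(A_2)$ by the Harris inequality.

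For $r$ uniform variables and $a+(r-1)b\le1$, the ballot formula [11] reads

$$P\big(U_{(j)}\le a+(j-1)b\ \text{ for all }j\le r\big)=a(a+rb)^{r-1}.$$

It gives $P(A_2)=\delta+(1-\delta)/s$. Used with $\delta=0$, it also gives $\rho_s\ge1/s$.

For $A_1$, let $N(u)$ be the number of variables exceeding $u$. Then

$$Y(u)=\Big(1+\frac\delta{1-u}\Big)^{N(u)},\qquad 0\le u<1,$$

is a martingale starting from $(1+\delta)^{s-1}$. Suppose $A_1$ fails at $j$. At $u=(1+\delta)j/s$ we then have $N(u)\ge s-j$, so $Y(u)\ge e^{s\psi(j/s)}$, where

$$\psi(x)=(1-x)\ln(1+\delta/v),\qquad v=1-(1+\delta)x .$$

Since $\psi'=\delta/v-\ln(1+\delta/v)\ge0$, it follows that $Y(u)\ge(1+\delta)^s$. The maximal inequality gives $P(A_1)\ge\delta/(1+\delta)$. Hence $\rho_s\gtrsim\delta^2\asymp s^2/n^2$. ∎

For $M\ge n^{3/4}$, call $s$ *admissible* if $|M-s-d(s)|\le n/\sqrt M$. There are $\asymp n/\sqrt M$ admissible integers, all between $M/2$ and $\min(2M,n)$. By Lemma 3, each of them satisfies

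$$P(M,M-2s)\gtrsim M^{3/2}/n^2. \tag{19}$$

### B. Functions of the magnetization

We show that every function $F(M)$ satisfies

$$\operatorname{Var}F\lesssim\sqrt n\,\mathcal E(F). \tag{20}$$

*Large magnetization.* Let $B\ge4$, and suppose $M>Bn^{4/5}$. Let $Q(M,\cdot)$ be the law of $M-2s$ for a uniformly chosen admissible $s$, and define $Q$ by reflection for negative $M$. Then $Q\lesssim\sqrt M/n$, and (19) gives $P\gtrsim n^{-1/5}Q$.

Write the new state as $-N$. Admissibility gives

$$|N-(s-d(s))|\le\frac n{\sqrt M},\qquad N\ge\frac M4,\qquad M-N\ge\frac{s^2}{2n}-\frac{2n}{\sqrt M}\ge\frac{M^2}{16n}.$$

By (18), $\pi(M)\le e^{1-cB^5/16}\pi(N)$. Since $s-d(s)$ has slope at least $\frac13$, only $O(n/\sqrt N)$ values of $M$ lead to a given $N$.

None of these constants depends on $B$. We can therefore fix $B$ so large that $\sum_M\pi(M)Q(M,M')\le\pi(M')/4$ for every $M'$. Using $F(M)^2\le2(F(M)-F(M'))^2+2F(M')^2$, we obtain

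$$\sum_{|M|>Bn^{4/5}}\pi F^2\le O(n^{1/5})\,\mathcal E(F)+\frac12\sum_M\pi F^2. \tag{21}$$

*Small magnetization.* Cover $|M|\le Bn^{4/5}$ by the symmetric blocks

$$I_j=\{M:\ j\le|M|^{3/2}/n<j+1\},\qquad 0\le j\lesssim n^{1/5}.$$

The block $I_j$ has $\ell_j\asymp n^{2/3}(j+1)^{-1/3}$ points. By (18), $\pi$ is comparable to a constant $\pi_j$ on $I_j\cup I_{j+1}$.

Take $M,N\ge0$ in this union, not both zero, and put $s=(M+N)/2$. Both $|M-N|$ and $d(s)$ are $O(n/\sqrt s)$. Lemma 3 therefore gives

$$P(M,-N)\gtrsim(j+1)/n .$$

So the transitions within $I_j\cup I_{j+1}$ contain a complete bipartite graph between the two signs.

Let $\mathcal D_j$ be the part of $\mathcal E(F)$ due to these transitions, so that $\sum_j\mathcal D_j\le2\mathcal E(F)$. The bipartite graph bounds the unweighted sum of squared deviations of $F$ from its mean on $I_j\cup I_{j+1}$ by a constant times $n\mathcal D_j/((j+1)\ell_j\pi_j)$.

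Let $F_j$ be the unweighted mean of $F$ on $I_j$. Since $(j+1)\ell_j^3\asymp n^2$, we get

$$\sum_{I_j}\pi(F-F_j)^2\lesssim n^{1/3}\mathcal D_j,\qquad (F_{j+1}-F_j)^2\lesssim r_j\mathcal D_j,\qquad r_j=\frac1n\sum_{M\in I_j}\frac1{\pi(M)} .$$

The discrete Hardy inequality [12] states that

$$\sum_j\pi(I_j)(F_j-F_0)^2\le4\max_j\Big(\sum_{i>j}\pi(I_i)\sum_{i\le j}r_i\Big)\sum_j\frac{(F_{j+1}-F_j)^2}{r_j}.$$

For $0\le N\le b\le M$ we have $M^4-N^4\ge(M-b)^4+(b-N)^4$. By (18), the maximum is therefore $\lesssim n^{-1}(n^{3/4})^2=\sqrt n$.

Subtract a constant so that $F_0=0$. The blocks then contribute $O(\sqrt n)\,\mathcal E(F)$ to $\sum\pi F^2$. Together with (21), this proves (20).

### C. All other functions

The Wolff chain commutes with permutations of the sites, and hence with the projection $f\mapsto E[f\mid M]$. It is enough to treat $f$ with $E[f\mid M]=0$. Put $R(M)=E[f^2\mid M]^{1/2}$.

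Condition on the old and new magnetizations $M,M'$, and let $s=|M-M'|/2$. The move then deletes a uniform $s$-subset from a uniform $k$-subset, namely the set of spins with the sign of the seed.

Deleting one random element of a uniform $k$-subset has squared maximal correlation

$$\frac{(k-1)(n-k)}{k(n-k+1)}\le\frac{k-1}k ,$$

as follows from the spectrum of the Bernoulli–Laplace model [13]. After $s$ deletions the maximal correlation is thus at most $\sqrt{1-s/k}\le1-s/2n$. With $R'=R(M')$,

$$2\mathcal E(f)\ge E\Big[R^2+R'^2-2\Big(1-\frac s{2n}\Big)RR'\Big]\ge\mathcal E(R)+\frac1{2n}E[sR^2].$$

Let $G$ be the event $n^{3/4}\le M\le2n^{3/4}$. By (18), $\pi(G)\gtrsim1$. On $G$, (19) gives $E[s\mid M]\gtrsim\sqrt n$. Applying (20) to $R$, we conclude that

$$\sqrt n\,\mathcal E(f)\gtrsim\operatorname{Var}R+E[R^2\mathbf 1_G]\gtrsim ER^2=\operatorname{Var}f .$$

Theorem 3 is proved. ∎

## VIII. Other Developments in Cluster Algorithms

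Rigorous work on the Wolff algorithm is scarce. Cui and Gong [14] proved Poincaré and log-Sobolev inequalities for the one-dimensional model. On general graphs one can proceed indirectly. Equation (12) bounds the Wolff gap below by $2/n$ times the Swendsen–Wang gap, and Ullrich [15] bounded the latter by the single-bond gap. Guo and Jerrum [16] proved that single-bond dynamics mixes in polynomial time, and Feng, Guo and Zhang [17] recently reduced that time to $O(nm\ln m)$. For uniform couplings this route gives $\tau=O(n^2m)$, the best general bound we can extract from the literature. Theorem 1 replaces it by $O(n\ln^4n)$.

Several ingredients of our proof come from earlier work. Unwinding the cycles of two even subgraphs goes back to Jerrum and Sinclair [18]. Its combination with the coupling of [5] and a decomposition of the covariance appears in [17], for a monotone function paired with the edge count. Lemma 1 and its use in Lemma 2 adapt the fluctuation argument of Aizenman, Kesten and Newman [19], in the martingale form of Hutchcroft [20]. The dyadic splitting is that of Rademacher and Menshov. The new steps are the Proposition and the identification (17) of switched paths with cluster growth.

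Li and Sokal [21] proved the specific-heat bound for the Swendsen–Wang algorithm, and Theorem 2 follows their idea of comparing the energy with the number of open bonds. Wiseman and Domany [22] raised the question of whether it holds for single clusters, and we know of no earlier proof. Coddington and Baillie [23] suggested from simulations that $\bar\tau$ is in fact proportional to $C_H$.

The mean-field value $z=0$ was predicted in [24]. Persky, Ben-Av, Kanter and Domany [25] derived it below $T_c$ from a deterministic recursion for the magnetization and supported it by simulations. Theorem 3 proves it at $T_c$, for all observables.

Two limitations remain. Our bounds concern the relaxation time, not the mixing time from the worst starting state. On finite-dimensional critical lattices, the upper bound in (6) is far above the measured exponents, and the suggestion of [23] is still open.

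## IX. Application in Image Processing

Theorem 1 needs no homogeneity, so it applies to any ferromagnetic Ising prior on an image, including priors with edge-dependent couplings. By (2), it bounds the correlation time of every statistic used to estimate the parameters of such a prior.

The theorem also covers inhomogeneous fields $h_x\ge0$. Add one site $0$, coupled to each $x$ with strength $h_x$, and run the algorithm on the enlarged graph. The variables $\sigma_0\sigma_x$ then have the desired distribution, and the bound holds with $n+1$ sites and at most $m+n$ edges. The restoration posteriors discussed in [1] generally have fields of both signs, and our results do not apply to them.
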